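\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newcommand{\eb}[1]{\emph{\textbf{#1}}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sD}{\mathsf{D}}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Classification results for Teichm\"uller curves]{Hodge-Teichm\"uller planes and classification results for Teichm\"uller curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

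\begin{abstract}
We list all non-arithmetic Teichm\"uller curves in the minimal stratum in genus 3. They are the curves of the regular heptagon and dodecagon, and the Prym curves. In particular exactly one is algebraically primitive.

In every genus, we also show that a Veech surface in a hyperelliptic component whose trace field has degree at least 3 is a cover of a regular polygon surface. Both proofs use the differential equations that Hodge-Teichm\"uller planes impose along the curve.
\end{abstract}

\maketitle

\section{Introduction}

\head{Context.} The trace field of a Teichm\"uller curve in genus $g$ has degree between $1$ and $g$. The curve is \emph{arithmetic} if the degree is $1$ and \emph{algebraically primitive} if it is $g$.

Matheus and Wright \cite{MW} proved that the minimal stratum in prime genus $g\ge3$ contains only finitely many algebraically primitive curves. With Nguyen, they obtained finiteness of non-arithmetic curves in $\cH(4)^{hyp}$. Finiteness of algebraically primitive curves was then proved for all of genus 3 by Bainbridge-Habegger-M\"oller \cite{BHM}, and for hyperelliptic components with $g\geq 3$ by Apisa \cite{Ap}. Eskin-Filip-Wright \cite{EFW} proved that every stratum contains only finitely many curves with trace field of degree at least 3.

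These theorems do not say what the curves are. Primitive curves in genus 2 were listed by McMullen \cite{Mc1,Mc2}. In higher genus the algebraically primitive curves have been listed in $\cH(2,2)^{hyp}$ by Winsor \cite{Wi}, and recently by Lee in $\cH(g-1,g-1)^{hyp}$ for $g\ge 3$ \cite{L1} and in $\cH(2g-2)^{hyp}$ for $g\ge5$ \cite{L2}. This leaves open the conjecture of Bainbridge and M\"oller \cite[Ex.~14.4]{BM} that the heptagon gives the only algebraically primitive curve in $\cH(4)^{hyp}$.

\head{Statement of results.} For $n\geq 5$, let $\Pi_n$ be Veech's surface \cite{V}, glued from two regular $n$-gons if $n$ is odd and from one if $n$ is even. Up to scale it is $dx/y$ on $y^2=x^n-1$, respectively on $y^2=x(x^{n/2}-1)$. Its trace field is $\bQ(\cos 2\pi/n)$. The \emph{Prym locus} in $\cH(4)^{odd}$ consists of the forms negated by an involution with quotient of genus one.

\begin{thm}\label{T:H4}
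A non-arithmetic Teichm\"uller curve in $\cH(4)$ is generated by $\Pi_7$ or $\Pi_{12}$, or lies in the Prym locus. In particular, $\Pi_7$ generates the only algebraically primitive Teichm\"uller curve in $\cH(4)$.
\end{thm}

The curves in the Prym locus were constructed by McMullen \cite{Mc3} and classified by Lanneau-Nguyen \cite{LN}. So Theorem \ref{T:H4} completes the list of non-arithmetic curves in $\cH(4)$, and it proves the Bainbridge-M\"oller conjecture.

\begin{thm}\label{T:hyp}
Let $M$ be a Veech surface in $\cH(2g-2)^{hyp}$ or $\cH(g-1,g-1)^{hyp}$ whose trace field has degree at least $3$. Then $M$ is a translation cover of a surface in the $GL^+(2,\bR)$--orbit of some $\Pi_n$.
\end{thm}

The bound $3$ cannot be lowered, as genus 2 shows. An algebraically primitive surface covers nothing of lower genus, so we get the following. It contains Lee's classifications and adds $\cH(4)^{hyp}$ and $\cH(6)^{hyp}$.

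\begin{cor}
The algebraically primitive Teichm\"uller curves in hyperelliptic components of genus $g\ge3$ are those of $\Pi_{2g+1}$ and $\Pi_{4g+2}$ when $2g+1$ is prime, and that of $\Pi_{4g}$ when $g$ is a power of two.
\end{cor}

By a \emph{plane} over a Teichm\"uller curve we mean a rank two real subvariation of Hodge structure of $H^1$. Its fibers are Hodge-Teichm\"uller planes in the sense of \cite{MW}. The main theorems follow from the next two.

\begin{thm}\label{T:two}
Suppose a Teichm\"uller curve in a hyperelliptic component has two planes orthogonal to each other and to the tautological plane. If there are two zeros, suppose also that both planes are Galois conjugates of the tautological one. Then each surface on the curve covers a torus or a surface in the orbit of some $\Pi_n$.
\end{thm}

\begin{thm}\label{T:odd}
Every non-arithmetic Teichm\"uller curve in $\cH(4)^{odd}$ lies in the Prym locus.
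\end{thm}

\begin{proof}[\eb{Proof of Theorems \ref{T:H4} and \ref{T:hyp} using Theorems \ref{T:two} and \ref{T:odd}.}]
A Veech surface covering a torus is arithmetic. By Theorem \ref{T:M} below, a trace field of degree at least 3 provides two non-tautological conjugate planes. This gives Theorem \ref{T:hyp}.

In genus 3 a quadratic trace field provides one such plane, and the complement of the two conjugate planes is another. So a non-arithmetic Veech surface in $\cH(4)^{hyp}$ covers a surface of genus at least 2 in the orbit of some $\Pi_n$. A cover from genus 3 to genus 2 is unramified and has more than one zero. Hence the cover is trivial and $n\in\{7,12\}$. Theorem \ref{T:odd} treats the other component. Finally, $\Pi_{12}$ and the Prym curves have trace fields of degree at most 2.
\end{proof}

\head{More on the proofs.} The earlier classifications work mainly at the cusps. We work in the interior of the curve, with second derivatives of periods. The possible use of such derivatives is suggested at the end of \cite{MW}.

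In a hyperelliptic component, each plane gives a quadratic equation for the velocities of the branch points. A degree count shows that the equations of two planes agree. This leads to a wave equation, which we solve explicitly.

In $\cH(4)^{odd}$, the coefficients of the quartic are modular forms on the Teichm\"uller curve. The planes give identities between these forms, and finiteness of a Mordell-Weil group gives a divisibility. Counting zeros then shows that the coefficients of odd weight vanish.

\head{References.} Locating the eigenforms by the Harder-Narasimhan filtration of Yu-Zuo \cite{YZ} is an idea of \cite{BHM}. It is also the starting point of \cite{L2}, where Chebyshev polynomials appear at the cusps. Chebyshev models for Veech's curves go back to Lochak \cite{Lo}. For Higgs fields as modular forms, see M\"oller-Zagier \cite{MZ}. The sections of the Jacobian used in Section \ref{SS:theta} are a form of the Chow-Heegner points of \cite{DRS}.

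\head{Organization.} Section \ref{S:def} states the results we quote. Section \ref{S:hyp} proves Theorem \ref{T:two} and Section \ref{S:odd} proves Theorem \ref{T:odd}. Section \ref{S:open} says what we could not do.

\section{Definitions and background}\label{S:def}

\subsection{Teichm\"uller curves.} We parametrize the Teichm\"uller disk of $(X,\omega)$ by $t\in\bH$, with $\omega_t=\operatorname{Re}\omega+t\operatorname{Im}\omega$ on $X_t$. All periods of $\omega_t$, absolute or relative, are then affine functions of $t$. We write $z$ for a primitive of $\omega_t$, and $\nabla$ for the Gauss-Manin derivative in $t$. A dot denotes $d/dt$. Forms of the second kind are paired by $\langle\eta,\eta'\rangle=\sum\Res\,(\int\eta)\,\eta'$, a constant multiple of the cup product.

We replace the Teichm\"uller curve by a finite unramified cover $B$ that carries a family with marked zeros and unipotent monodromy at the cusps. The Hodge bundle $E$ extends to the compactification $\overline B$.

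\begin{thm}[M\"oller \cite{M1,M2}]\label{T:M}
If the trace field $K$ has degree $d$, there is an orthogonal splitting $H^1=\bL_0\oplus\dots\oplus\bL_{d-1}\oplus\bW$ of variations of Hodge structure. Here $\bL_0$ is the tautological plane, its logarithmic Higgs field is an isomorphism on $\overline B$, and the $\bL_j$ are its Galois conjugates. Their sum is the $H^1$ of a quotient $A\to B$ of the family of Jacobians, with real multiplication by $K$. Every section of $A\to B$ is torsion.
\end{thm}

\subsection{The position of a plane.}

\begin{thm}[Yu-Zuo \cite{YZ}]\label{T:YZ}
In a hyperelliptic component or in $\cH(4)^{odd}$, the order of vanishing at the zeros of $\omega$ filters $E$ by subbundles $E_0\subset\dots\subset E_{g-1}=E$. The successive quotients are line bundles of strictly decreasing positive degrees. In $\cH(4)^{odd}$ every fiber, including those over the cusps, is irreducible and has Weierstrass semigroup $\langle 3,4\rangle$ at the zero.
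\end{thm}

Put $E_{-1}=0$. The next lemma is essentially in \cite[\S4]{BHM}.

\begin{lem}\label{L:pos}
In this situation, let $\bL$ be a plane and $L=\bL^{1,0}$. There is an $n$, the \emph{position} of $\bL$, such that $E_n=E_{n-1}\oplus L$ and $E_{n-1}\perp\bL$. Orthogonal planes have different positions, and the Higgs field of $\bL$ is not zero.
\end{lem}

\begin{proof}
Take $n$ minimal with $L\subset E_n$. Then $\deg L\le\deg E_n/E_{n-1}$, so the orthogonal projection $E\to L$ kills $E_{n-1}$ for degree reasons. This gives the splitting and the claim on positions. Since $\deg L>0$, the bundle $L$ is not flat.
\end{proof}

Away from the zeros of the Higgs field, choose a generator $\eta$ of $L$ with $\langle\eta,\nabla\eta\rangle$ constant. We call it \emph{normalized}. Then $\nabla^2\eta=S\eta$, where $-2S$ is the Schwarzian derivative of the period map of $\bL$. So $S\,dt^2$ is meromorphic on $\bH$ and invariant under a lattice.

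\section{Two planes in a hyperelliptic component}\label{S:hyp}

In this section we prove Theorem \ref{T:two}. We work over a small disk in $\bH$, which we shrink freely. Write $X_t$ as $y^2=f(x,t)$, with $\omega_t=dx/y$ and $D=\deg_x f\in\{2g+1,2g+2\}$. Then $E_n$ consists of the forms $Q\,dx/y$ with $\deg Q\le n$.

\subsection{Outline and strategy.} Define $T_\Delta$ by $T_\Delta(2\cosh\theta)=2\cosh\Delta\theta$.

\begin{prop}\label{P:cheb}
Under the hypotheses of Theorem \ref{T:two}, there are a polynomial $\phi(x,t)$ in $x$, integers $\Delta\ge5$ and $\alpha_\pm\in\{0,1\}$, and functions $\kappa(t)$ and $\epsilon(t)$ with $\epsilon$ non-constant, such that
\[
f\phi_x^2=\kappa\,(\phi-2)^{\alpha_+}(\phi+2)^{\alpha_-}\bigl(T_\Delta(\phi)-\epsilon\bigr).
\]
\end{prop}

\begin{proof}[\eb{Proof of Theorem \ref{T:two} using Proposition \ref{P:cheb}.}]
The map $(s,Y)=(\phi,y\phi_x/\sqrt\kappa)$ shows that, up to scale, $(X_t,\omega_t)$ covers
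\[
M_\epsilon=\bigl(Y^2=(s-2)^{\alpha_+}(s+2)^{\alpha_-}(T_\Delta(s)-\epsilon),\ ds/Y\bigr).
\]
If $\alpha_+=\alpha_-=1$, the substitution $\sigma=T_\Delta(s)$ turns $\Delta\,ds/Y$ into $d\sigma/\sqrt{(\sigma^2-4)(\sigma-\epsilon)}$, so $M_\epsilon$ covers a torus.

Otherwise, rescale $s$ by $\epsilon^{1/\Delta}$ to extend the family to $M_\infty$, given by $Y^2=s^{\alpha_++\alpha_-}(s^\Delta-1)$. This surface covers $\Pi_\Delta$ or equals $\Pi_{2\Delta}$. Up to scale, the absolute and relative periods of $M_{\epsilon(t)}$ are fixed rational combinations of those of $\omega_t$. So its period vector stays in the complexification of a fixed real plane. By analytic continuation this persists along the whole family. Hence all the $M_\epsilon$, including $M_\infty$, lie in one $GL^+(2,\bR)$--orbit.
\end{proof}

\subsection{One plane.} Each class in $H^1(X_t,\bC)$ is represented by a unique residue-free form $Q\,dx/y$ with $\deg Q\le D-2$. We identify the class with $Q$. Taking residues at infinity, $\langle Q,Q'\rangle$ vanishes if $\deg Q+\deg Q'<D-2$. It is nonzero if the sum equals $D-2$ and $\deg Q<g$. All primitives are based at a root of $f$, so they are odd under the hyperelliptic involution. The function $z_{tt}$ is single valued, and is $O(x^{1-D/2})$ at infinity.

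Let $\bL$ be one of the two planes and $n\ge1$ its position. Put
\[
m=D-2-n,\qquad e=m-n\ge1 .
\]
By Lemma \ref{L:pos}, every $Q\in\bL$ has degree at most $m$. Let $U_Q$ and $V_Q$ be the polynomials of degree less than $D$ with values $\dot\xi Q(\xi)$ and $\dot\xi^2Q(\xi)$ at each root $\xi(t)$ of $f$.

\begin{lem}\label{L:UV}
If $Q\in\bL$, then $\deg U_Q\le m+1$ and $\deg V_Q\le m+2$.
\end{lem}

\begin{proof}
By linearity we may take $Q$ flat. Its primitive $I$ has constant periods, so $I_t$ is single valued and odd. Near $\xi$ we have $I_t=-\dot\xi I_x+O((x-\xi)^{1/2})$, and at infinity $I_t=O(x^{m+1-D/2})$. So $I_t=-U_Q/y$ and $\deg U_Q\le m+1$.

Now consider the rational function of $x$ given by
\[
2z_{xt}I_t+z_xI_{tt}-z_{tt}I_x=(z_tI_t)_x+(z_xI_t-z_tI_x)_t .
\]
Near $\xi$, use the primitives based at $\xi$. Then $z_xI_t-z_tI_x$ is regular, and $z_tI_t$ has a simple pole with residue $\dot\xi^2Q(\xi)/f_x(\xi)$. So our function has the same polar parts as $(V_Q/f)_x$. By the left side it is $O(x^{-n-1})$ at infinity. Hence it equals $(V_Q/f)_x$, and $\deg V_Q\le D-n=m+2$.
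\end{proof}

Let $P$ be a normalized generator of $\bL^{1,0}$ and let $P^*=\nabla P$. Their degrees are exactly $n$ and $m$. Let $F$ and $F^*$ be their primitives. The function $F_{tt}-SF$ is single valued, and
\begin{equation}\label{E:decay}
F_{tt}-SF=O(x^{-e/2})\quad\text{at infinity.}
\end{equation}
Indeed, the value of $F$ at a point at infinity is a fixed rational combination of periods, so $\partial_t^2-S$ kills it. For odd $D$ this holds because the point is a Weierstrass point. For even $D$ it holds by the last assertion of Theorem \ref{T:M}.

Expanding in powers of $(x-\xi)^{1/2}$ and using \eqref{E:decay}, we find a polynomial $C$ of degree at most $n+1$ with
\begin{equation}\label{E:C}
F_{tt}-SF-Pz_{tt}=C/y,\qquad P_x\dot\xi^2+2P_t\dot\xi+C=0\ \text{ at each }\xi .
\end{equation}

\begin{lem}\label{L:web}
If $Q$ lies in a plane of position at least $n$, then
\begin{equation}\label{E:web}
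P_xV_Q+2P_tU_Q+CQ=0 .
\end{equation}
\end{lem}

\begin{proof}
The left side vanishes at the $D$ roots of $f$. By Lemma \ref{L:UV} its degree is at most $n+m+1=D-1$.
\end{proof}

Put
\begin{gather*}
p=F_x,\qquad u=F^*-F_t,\qquad v=V_P/y,\\
p^*=F^*_x,\qquad u^*=SF-F^*_t,\qquad v^*=V_{P^*}/y .
\end{gather*}
As in Lemma \ref{L:UV}, $u=U_P/y$ and $u^*=U_{P^*}/y$. Moreover $\deg U_P=m+1$ exactly, because $F^*$ dominates $F_t$. It follows that
\begin{equation}\label{E:indep}
PU_{P^*}-P^*U_P\ne0 .
\end{equation}

\begin{lem}\label{L:Z}
The function $Z=u^2-pv$ satisfies
\[
Z_x=2(p^*u-pu^*),\qquad Z_t=c-2(uu^*-pv^*),
\]
where $c$ depends only on $t$.
\end{lem}

\begin{proof}
The functions $Z$, $p^*u-pu^*$ and $uu^*-pv^*$ are polynomials in $x$, since their numerators vanish at the roots of $f$. At infinity $p=O(x^{-e/2-1})$, while $u,u^*=O(x^{e/2})$ and $v,v^*=O(x^{e/2+1})$. Use $u_x=p^*-p_t$, $u_t+u^*=SF-F_{tt}$ and \eqref{E:decay} to get
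\begin{align*}
Z_x-2(p^*u-pu^*)&=2pu^*-2up_t-(pv)_x=O(x^{-1}),\\
Z_t+2(uu^*-pv^*)&=2u(u_t+u^*)-(pv)_t-2pv^*=O(1).\qedhere
\end{align*}
\end{proof}

\subsection{Two planes.} Index the two planes by $i=1,2$, with $n_1<n_2$. By Lemma \ref{L:web}, both vectors $(P_{i,x},2P_{i,t},C_i)$ annihilate $(V_Q,U_Q,Q)$ for $Q=P_2$ and for $Q=P_2^*$. By \eqref{E:indep} they are proportional. So
\[
\beta=P_{i,t}/P_{i,x}\quad\text{and}\quad C_i/P_{i,x}\quad\text{do not depend on }i.
\]

Let $\mathcal M$ be the field of meromorphic functions on the disk. Let $\mathcal K$ be the field of constants of the derivation $\partial_t-\beta\partial_x$ of $\mathcal M(x)$. It contains $P_1$ and $P_2$. As a field of constants, it is linearly disjoint from $\mathcal M$ over $\bC$, so it is finite over $\bC(P_1)$. By L\"uroth's theorem it has genus zero, so $\mathcal K=\bC(\phi)$. Place the pole of $\phi$ below $x=\infty$. Since $P_i$ has no other pole, $\phi$ is a polynomial in $x$, and
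\[
P_i=R_i(\phi),\qquad R_i\in\bC[s],\qquad \nu_i:=\deg R_i,\qquad 1\le\nu_1<\nu_2 .
\]
We take the $R_i$ monic. We choose the disk so that $N=\deg_x\phi$ is minimal. Then shrinking the disk does not change $\mathcal K$.

From now on we use the coordinates $(s,t)$ with $s=\phi$, and regard $x$ as an algebraic function of $s$. Put
\[
H=\phi_x^2(\beta^2-C_i/P_{i,x}),\qquad w=z_s^2=1/(f\phi_x^2).
\]
Note that $HR_i'=\phi_t^2R_i'-\phi_xC_i$ is a polynomial in $x$.

In the new coordinates $F_s=Rz_s$, and the chain rule turns \eqref{E:C} into $F_{tt}-SF-Rz_{tt}=-HR'z_s$. Differentiating in $s$ gives
\begin{equation}\label{E:wave}
z_{tt}=(Hz_s)_s+Gz_s,\qquad\text{where}\quad HR_i''-GR_i'=S_iR_i .
\end{equation}
The first equation shows that $G$ does not depend on $i$. The second is then a linear system for $H$ and $G$, and $J=R_1''R_2'-R_2''R_1'\neq0$. Hence
\[
(H,G)=S_1\,(H^1,G^1)+S_2\,(H^2,G^2),\qquad H^1=\frac{R_1R_2'}{J},\quad H^2=-\frac{R_2R_1'}{J},
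\]
where $H^j$ and $G^j$ are rational functions of $s$ alone. At infinity, $H=H_\infty s^2+O(s)$ and $G=G_\infty s+O(1)$, with
\[
S_i=\nu_i\bigl((\nu_i-1)H_\infty-G_\infty\bigr).
\]

Define $p,p^*,u,u^*$ by the same formulas as before, but in the coordinates $(s,t)$. This replaces $(p,u)$ by $(p/\phi_x,\,u+\beta p)$, and likewise $(p^*,u^*)$. After eliminating $v$ and $v^*$ by \eqref{E:web}, Lemma \ref{L:Z} reads
\[
Z=u^2-Hp^2,\qquad Z_s=2(p^*u-pu^*),\qquad Z_t=c-2(uu^*-Hpp^*).
\]
Substitute $p=Rz_s$, $p^*=p_t+u_s$ and $u^*=-u_t-Rz_{tt}+HR'z_s$, and use \eqref{E:wave}. In terms of $\psi_i=u_iz_s/R_i$, the last two equations become
\begin{gather}
\psi_{i,t}=-Hw_s-(\tfrac32H_s+G)w,\label{E:F1}\\
Hw_t+\tfrac12H_tw+(H\psi_i)_s+G\psi_i=-c_i/(2R_i^2).\label{E:F2}
\end{gather}

We record three facts about these equations.

(a) \emph{At infinity.} Put $a=(D-2)/2N$, so that $a>\nu_2\ge2$. Then $w\asymp s^{-2a-2}$ and $\psi_i\sim\ell_is^{-2\nu_i-1}$ with $\ell_i\ne0$. By \eqref{E:F1}, $\ell_i$ is constant. By \eqref{E:F2},
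\[
c_i=2\ell_i\bigl((2\nu_i-1)H_\infty-G_\infty\bigr).
\]

(b) \emph{At a fixed $s_0\in\bC$.} For generic $t$, near a point of $X_t$ over $s_0$, the family has local coordinates $((s-s_0)^{1/k},t)$ for some $k\ge1$. The form $\omega$ does not vanish there. So
\[
z_s\asymp(s-s_0)^{1/k-1},\qquad z_{tt}=O(1),\qquad R_i\psi_i=o\bigl((s-s_0)^{-1}\bigr).
\]

(c) \emph{Some branch value moves.} The family is not isotrivial, so some branch value $b(t)$ of $s\colon X_t\to\mathbb P^1$ is non-constant. The most singular terms of \eqref{E:wave} give $\dot b^2=H(b)$. In particular $H\neq0$.

\subsection{Separation of variables.}

\begin{lem}\label{L:sep}
The functions $S_1$ and $S_2$ are linearly dependent over $\bC$.
\end{lem}

\begin{proof}
Suppose not. By \eqref{E:F1}, $r=\psi_2-\psi_1$ does not depend on $t$. Subtract the two equations \eqref{E:F2}. By (a), both sides of the result are linear in $(S_1,S_2)$, with coefficients independent of $t$. So we may set $S_1=0$ and $S_2=1$. Then $G_\infty=(\nu_1-1)H_\infty$ and $H_\infty\ne0$, so $c_2\ne0$. We obtain
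\begin{equation}\label{E:r}
(H^2r)_s+H^2r\,R_1''/R_1'=c_1/(2R_1^2)-c_2/(2R_2^2),\qquad c_2\neq0 .
\end{equation}

Since $\nu_2>\nu_1$, there is a root $s_0$ of $R_2$ whose multiplicity $\mu$ exceeds its multiplicity in $R_1$. We claim that $H^2(s_0)=0$. Let $l$ be the order of $R_1-R_1(s_0)$ at $s_0$.

If $l\ne\mu$, then $J$ has order $l+\mu-3$, and $H^2$ has order $2$. If $l=\mu$, then $R_1(s_0)\neq0$, so $H^2/H^1$ has order $\mu$. Also $H^1R_2'$ has no finite poles, because $HR_2'$ has none and the $S_i$ are independent. So $H^2$ has order at least $1$. This proves the claim.

By (b), $r$ has order greater than $-\mu-1$. So the left side of \eqref{E:r} has order greater than $-\mu-1\ge-2\mu$. The right side has order $-2\mu$, a contradiction.
\end{proof}

Thus $H=\gamma(t)H_0(s)$ and $G=\gamma(t)G_0(s)$, where $\gamma$ is a constant multiple of a nonzero $S_i$. By (a), the $c_i/\gamma$ are constant. Define $\tau(t)$, $\theta(s)$, $\varrho(s)$ and $q$ by
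\[
\dot\tau^2=\gamma,\qquad d\theta=\frac{ds}{\sqrt{H_0}},\qquad\frac{\varrho'}{\varrho}=\frac{H_0'/2+G_0}{H_0},\qquad q=\dot\tau\varrho z_\theta^2=\dot\tau\varrho H_0w .
\]
Divide \eqref{E:F2} by $\gamma$, differentiate in $\tau$, and use \eqref{E:F1}. This gives
\begin{equation}\label{E:ww}
H_0(\dot\tau w)_{\tau\tau}=(\partial_s\circ H_0+G_0)(H_0\partial_s+\tfrac32H_0'+G_0)(\dot\tau w).
\end{equation}
Equations \eqref{E:ww} and \eqref{E:wave} say that
\begin{equation}\label{E:free}
q_{\tau\tau}=q_{\theta\theta},\qquad z_{tt}=\gamma\varrho^{-1}(\varrho z_\theta)_\theta .
\end{equation}

\begin{lem}\label{L:H0}
After an affine change of $s$ and rescaling of $\gamma$ and $\varrho$,
\[
H_0=s^2-4,\qquad \varrho H_0=(s-2)^{\alpha_+}(s+2)^{\alpha_-},\qquad\alpha_\pm\in\{0,\tfrac12,1,\tfrac32\}.
\]
\end{lem}

\begin{proof}
Let $s_0$ be a point where $H_0$ has order $j\le1$, and let $k$ be as in (b). We can normalize so that $\theta\asymp(s-s_0)^{1-j/2}$. By d'Alembert's formula, applied to Cauchy data at a small value of $\theta$, the solution $q$ extends holomorphically across $\theta=0$. It vanishes there to order at most one, since otherwise its Cauchy data would vanish.

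By (b) and \eqref{E:free}, $(\log\varrho z_\theta)_\theta=O(1/z_\theta)$. If $z_\theta$ were unbounded as $\theta\to0$, we would get $q\asymp z_\theta$, which is impossible. Since $z_\theta\asymp(s-s_0)^{j/2+1/k-1}$, the pair $(j,k)$ is $(0,1)$, $(1,1)$ or $(1,2)$.

So $H_0$ has no finite poles, and it is a polynomial of degree at most 2. Now \eqref{E:wave} and (b) show that $G_0$ has no finite poles, so it has degree at most 1.

Suppose $\deg H_0<2$. Then $G_\infty\ne0$. At infinity the right side of \eqref{E:ww} is of size $s^2w$ and the left side is smaller, a contradiction.

Suppose $H_0$ has a double root $s_0$. The same comparison at $s_0$ shows that $G_0(s_0)=0$. Then, by (b), the left side of \eqref{E:F2} is $o(1/R_i)$ at $s_0$. So $c_1=c_2=0$, and (a) gives $H_\infty=0$, a contradiction.

Hence we may take $H_0=s^2-4$, and $\varrho H_0$ has the stated form for some $\alpha_\pm$. At $s=\pm2$ we have $q\asymp\theta^{2\alpha_\pm+4/k-4}$ with $k\in\{1,2\}$. This exponent is $0$ or $1$, which gives the four values.
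\end{proof}

\begin{proof}[\eb{Proof of Proposition \ref{P:cheb}.}]
We have $s=2\cosh\theta$. Differentiating the second equation of \eqref{E:free} in $\theta$ gives
\[
(\partial_\tau^2-\partial_\theta^2)\sqrt q=\Omega\sqrt q,\qquad
\Omega=W(\tau)-\varrho^{1/2}(\varrho^{-1/2})_{\theta\theta},\qquad
W=\frac{(\dot\tau^{1/2})_{\tau\tau}}{\dot\tau^{1/2}} .
\]
By Lemma \ref{L:H0},
\[
\Omega=\Omega_\infty(\tau)+\frac{b_+}{s-2}+\frac{b_-}{s+2},
\]
where $b_\pm$ and $\Omega_\infty-W$ are constants. Write $q=q_1(\theta-\tau)-q_2(\theta+\tau)$. Comparing the equations for $q$ and $\sqrt q$ gives
\begin{equation}\label{E:Om}
\Omega=\frac{q_\theta^2-q_\tau^2}{4q^2}=-\frac{q_1'q_2'}{(q_1-q_2)^2}.
\end{equation}
So $\Omega$ satisfies Liouville's equation $(\partial_\theta^2-\partial_\tau^2)\log\Omega=8\Omega$, unless it is zero.

As $\theta\to+\infty$ we have $q\sim q_0(\tau)e^{-\Delta\theta}$, where $\Delta=2a+2-\alpha_+-\alpha_->3$. The wave equation gives $q_0''=\Delta^2q_0$. By \eqref{E:Om}, $4\Omega_\infty=\Delta^2-(q_0'/q_0)^2$.

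Suppose $q_0$ is a single exponential. Then $W$ is constant. The solutions of $\chi_{\tau\tau}=W\chi$ are spanned by $\dot\tau^{1/2}$ and $t\dot\tau^{1/2}$, and two of them have product $1$. So $1/\dot\tau$ is a polynomial in $t$ of degree at most 2. Then $\gamma\,dt^2$ has one or two poles on $\mathbb P^1$ and cannot be invariant under a lattice, a contradiction. So after translating $\tau$, the function $q_0$ is proportional to $\sinh\Delta\tau$, and
\[
1/\Omega_\infty=-2\Delta^{-2}(\cosh2\Delta\tau-1).
\]

If $(b_+,b_-)\neq(0,0)$, then $\Omega-\Omega_\infty$ is asymptotic to a nonzero multiple of $e^{-\delta\theta}$ with $\delta\in\{1,2\}$. The terms in $e^{-\delta\theta}$ of Liouville's equation give $\delta^2/\Omega_\infty-(1/\Omega_\infty)''=8$. This forces $\delta=2\Delta$, which is false. So $\Omega=\Omega_\infty$.

With $\xi_1=e^{-\Delta(\theta-\tau)}$ and $\xi_2=e^{-\Delta(\theta+\tau)}$, equation \eqref{E:Om} now reads
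\[
\frac{dq_1\,dq_2}{(q_1-q_2)^2}=\frac{d\xi_1\,d\xi_2}{(\xi_1-\xi_2)^2}.
\]
Integrating over rectangles shows that cross-ratios are preserved. So one M\"obius map sends $\xi_1$ to $q_1$ and $\xi_2$ to $q_2$. Since $q\asymp e^{-\Delta\theta}$, it follows that $q$ is proportional to $(\xi_1-\xi_2)/((1+\lambda\xi_1)(1+\lambda\xi_2))$ for a constant $\lambda$. That is,
\[
f\phi_x^2=\kappa(t)\,(s-2)^{\alpha_+}(s+2)^{\alpha_-}\bigl(e^{\Delta\theta}+\lambda^2e^{-\Delta\theta}+2\lambda\cosh\Delta\tau\bigr).
\]

By (c), $\lambda\ne0$. Divide by $\kappa$ and differentiate in $t$ at fixed $s$. This shows that $(s-2)^{\alpha_+}(s+2)^{\alpha_-}$ is rational in $x$, and then so is $e^{\Delta\theta}+\lambda^2e^{-\Delta\theta}$. Both therefore lie in $\mathcal K=\bC(s)$. The first gives $\alpha_\pm\in\{0,1\}$, so $\Delta\geq 2a>4$. The second is invariant under $\theta\mapsto-\theta$ and $\theta\mapsto\theta+2\pi i$, so $\lambda^2=1$ and $\Delta$ is an integer.
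\end{proof}

\section{The odd component of $\cH(4)$}\label{S:odd}

In this section we prove Theorem \ref{T:odd}. Notation starts afresh.

\subsection{Modular forms.} Fix a non-arithmetic curve in $\cH(4)^{odd}$, and let $p$ be the zero of $\omega$. There are three orthogonal planes. Number them $\bL_0,\bL_1,\bL_2$ by position. At least one of $\bL_1,\bL_2$ is a Galois conjugate of $\bL_0$.

Let $R$ be the ring of functions with poles only at $p$, and $R_j$ the subspace with pole order at most $j$. By Theorem \ref{T:YZ} and Lemma \ref{L:pos}, the holomorphic parts of $\bL_1$ and $\bL_2$ are generated by $x\omega$ and $y\omega$, where $x$ and $y$ have poles of order exactly 3 and 4. Each fiber, even over a cusp, is a quartic
\begin{gather*}
F=y^3+ay^2+by+G=0,\\
a=c_1x+c_4,\qquad b=c_2x^2+c_5x+c_8,\qquad G=x^4+c_3x^3+c_6x^2+c_9x+v .
\end{gather*}

Let $\cN$ be the cotangent line bundle at $p$. It has positive degree on $\overline B$, since $\cN^5=E_0$. A \emph{form of weight $j$} is a holomorphic section of $\cN^j$ over $\overline B$. Thus $c_j$ has weight $j$ and $v$ has weight 12. The weight of a divisor is its degree divided by $\deg\cN$. We often use that \emph{a form divisible by a divisor of larger weight is zero}.

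Over $\bH$ we trivialize $\cN$ so that $\omega_t=dx/F_y$. For $\phi\in R$ put
\[
\kappa(\phi)=\langle\nabla\omega,\phi\omega\rangle/\langle\nabla\omega,\omega\rangle .
\]
On products of $1,x,y$ this is the Kodaira-Spencer pairing (see Section \ref{SS:diff}). So $\kappa(x)=\kappa(y)=\kappa(xy)=0$. Also
\[
h=\kappa(x^2)\quad\text{and}\quad k=\kappa(y^2)
\]
are the Higgs fields of $\bL_1$ and $\bL_2$ divided by that of $\bL_0$. They are nonzero forms of weights 6 and 8. Put $m=\kappa(x^3)$. Since $F_y\omega$ and $F_x\omega$ are exact,
\begin{equation}\label{E:lin}
c_8=-3k-c_2h,\qquad c_9=-4m-3c_3h-c_1k .
\end{equation}
In particular $m$ is a form of weight 9.

\begin{lem}\label{L:cusp}
The form $h$ has no zero at a cusp. Neither has $k$, if $\bL_2$ is conjugate to $\bL_0$.
\end{lem}

\begin{proof}
A Higgs field vanishes at a cusp exactly when the local monodromy of its plane is trivial. This never happens for a conjugate of $\bL_0$. If it happened for $\bL_1$, then $x\omega$ would have no residues, so all nodes would lie on the line $x=0$. There are at least two nodes, because the curve is not arithmetic. But the cubic $F(0,y)$ cannot have two double roots.
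\end{proof}

\subsection{Outline and strategy.}

\begin{prop}\label{P:id}
The quotient $\alpha=m/h$ is a form of weight 3, and $\alpha^2=Ch$ for a constant $C$. Put $\eta=c_3+2\alpha$, $w=v-h^2$ and $u=c_6-\alpha^2+2h$. Then
\begin{align}
c_5w&=c_1k(2k+c_2h)+\eta h(3k+2c_2h),\label{E:I}\\
(\alpha c_4-c_1h)w&=c_1uh^2+\eta h^2(c_1\alpha-2c_4)\label{E:II}\\
&\quad+k\bigl(\alpha(3k+2c_2h)+2c_5h-c_1c_4h\bigr).\notag
\end{align}
\end{prop}

\begin{prop}\label{P:div}
If $\bL_1$ is conjugate to $\bL_0$, then $h$ divides $k$. If $\bL_2$ is conjugate to $\bL_0$, then $k$ divides $\eta h$.
\end{prop}

\begin{prop}\label{P:gcd}
If $\gcd(h,k)$ has weight at least 5, then $c_1$, $c_3$, $c_5$ and $\alpha$ are zero.
\end{prop}

\begin{prop}\label{P:eta}
The same conclusion holds if $\eta=0$ and $\bL_2$ is conjugate to $\bL_0$.
\end{prop}

\begin{proof}[\eb{Proof of Theorem \ref{T:odd} using Propositions \ref{P:id}--\ref{P:eta}.}]
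If $\bL_1$ is conjugate to $\bL_0$, then $\gcd(h,k)$ has weight 6. If $\bL_2$ is conjugate to $\bL_0$ and $\eta\neq0$, it has weight at least $8-3=5$. So Proposition \ref{P:gcd} or \ref{P:eta} always applies, and \eqref{E:lin} gives $c_9=0$ too. Then $x\mapsto-x$ is an involution negating $\omega$ and $y\omega$ and fixing $x\omega$. Its quotient has genus one.
\end{proof}

\subsection{Differentiating along the curve.}\label{SS:diff} Base $z$ at $p$, and use the coordinates $(z,t)$. For a function $\phi$ on the curve write $\phi'=\phi_z$, so that $x'=F_y$ and $y'=-F_x$. Put $\{\Phi\}=-\Res_p\Phi\,dz$.

Let $\zeta$ be a primitive of a form in the class $\nabla\omega$ with its only pole at $p$. If continuation along a loop sends $z$ to $z+A+tA'$, it sends $\zeta$ to $\zeta+A'$. Hence $\partial_t+\zeta\partial_z$ preserves $R$, and $\nabla(\phi\omega)=(\phi_t+(\zeta\phi)')\omega$. Multiply $\omega_t$ by a constant so that $\kappa(\phi)=\{\zeta\phi\}$. If $\phi_1\omega$ and $\phi_2\omega$ are holomorphic, we get $\kappa(\phi_1\phi_2)=-\langle\nabla(\phi_1\omega),\phi_2\omega\rangle$, as used above.

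Write a Laurent series at $p$ as $\Phi=\Phi_0+\Phi_1y+\Phi_2y^2$, with $\Phi_j\in\bC((1/x))$. Then $\{\Phi\}=[x^{-1}]\Phi_2$, where $[x^j]$ extracts a coefficient. Let $\Phi_-$ be the part of $\Phi$ with negative powers of $x$, and let $\overline\Phi=\Phi-2\Phi_-$. Put
\[
\psi=y^2+ay+b,\qquad\sigma=x^{-1}+hx^{-3}+mx^{-4},\qquad\zeta_0=\sigma\psi+k/x .
\]
Since $y\psi=-G$,
\begin{equation}\label{E:pair}
\begin{aligned}
\{\zeta_0\Phi\}&=[x^{-1}]\,\sigma\Phi_0+k\,[x^0]\,\Phi_2,\\
\{\zeta_0y\Phi\}&=-[x^{-1}]\,\sigma G\Phi_2+k\,[x^0](\Phi_1-a\Phi_2).
\end{aligned}
\end{equation}
So $\{\zeta_0\phi\}=\kappa(\phi)$ on $R_9$. By Serre duality we can change $\zeta$ by an element of $R$ so that $\zeta=\zeta_0+O(z)$.

The derivation $\sD=\partial_t+(\zeta-\zeta_0)\partial_z$ does not raise pole orders at $p$, and $\sD\phi+\zeta_0\phi'\in R$ for $\phi\in R$. Put $\Psi=\zeta_0F_y$ and $\Xi=\zeta_0F_x$. By \eqref{E:lin}, neither has a term in $y^2/x$. Therefore
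\begin{equation}\label{E:Dxy}
\sD x=-\Psi_-+\lambda_0+\lambda_1x,\qquad\sD y=\Xi_-+\mu_0+\mu_1x+\mu_2y,
\end{equation}
where the $\lambda_j$ and $\mu_j$ are holomorphic in $t$. We compute $\Psi$ and $\Xi$ from
\begin{equation}\label{E:psi}
\psi F_y=b\psi-3Gy-2aG,\qquad\psi F_x=G_x\psi-G(c_1y+b_x).
\end{equation}
For a form $c$ of weight $j$ put $\delta c=\dot c-j\lambda_1c/3$. This operator satisfies the Leibniz rule.

The class $\nabla\omega$ is flat. So for a family $\phi\in R_9$,
\begin{equation}\label{E:dk}
\tfrac{d}{dt}\kappa(\phi)=\{\zeta\phi_t+\tfrac12\zeta^2\phi'\}=\{\zeta_0\sD\phi+\tfrac12\zeta_0^2\phi'\}.
\end{equation}
The last equality holds because the two expressions differ by $O(z\phi)$, which has no residue against $dz$.

\begin{proof}[\eb{Proof of Proposition \ref{P:id}.}]
Where $h\ne0$, the form $\tilde x\omega$ with $\tilde x=x/\sqrt h$ is normalized. Let $I$ be its primitive based at $p$. Then $I_{tt}-SI+2\zeta\tilde x_t+\zeta^2\tilde x'$ is single valued, so it lies in $R$. The term $I_{tt}-SI$ vanishes to order 2 at $p$. Multiplying by $\phi\in R_6$ and taking the residue gives
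\begin{equation}\label{E:T}
T(\phi):=\{(2\zeta_0\sD x+\zeta_0^2x')\phi\}=(\dot h/h)\,\kappa(x\phi).
\end{equation}
By \eqref{E:dk}, $\dot m=\frac32T(x^2)=\frac32m\dot h/h$. So $m^2/h^3$ is a constant $C$, which gives the first assertion.

By \eqref{E:Dxy}, $T(\phi)=\{\zeta_0\phi\overline\Psi\}+2\kappa((\lambda_0+\lambda_1x)\phi)$. With $\Theta=b^2-2aG$,
\[
\Psi_0=\sigma\Theta+kb/x,\qquad\Psi_1=\sigma(ab-3G)+2ka/x,\qquad\Psi_2=\sigma b+3k/x .
\]
Expanding, we find
\begin{gather*}
\overline\Psi_2=c_2x+c_5-(c_5h+c_2m)x^{-2}-(c_8h+c_5m)x^{-3}-c_8mx^{-4},\\
[x^{-1}]\,\sigma G\overline\Psi_2=c_5w+c_2h(c_9-m)-c_8(c_3h+m),\\
[x^0](\overline\Psi_1-a\overline\Psi_2)=-c_1k-3(c_9+c_3h+m).
\end{gather*}
By \eqref{E:pair} and \eqref{E:lin}, the equation $T(y)=0$ is \eqref{E:I}.

Next put $\Theta_j=[x^j]\Theta$ and
\[
\pi_j=[x^j]\Psi_0=\Theta_{j+1}+h\Theta_{j+3}+m\Theta_{j+4}+k[x^{j+1}]b .
\]
Then \eqref{E:pair} gives
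\begin{equation}\label{E:Ts}
\begin{aligned}
T(1)&=\pi_0+h\pi_2+m\pi_3+c_5k+2\lambda_0,\\
T(x)&=-\pi_{-1}+h\pi_1+m\pi_2+2\lambda_1h,\\
T(x^2)&=-\pi_{-2}+h\pi_0+m\pi_1-k(c_5h+c_2m)+2\lambda_0h+2\lambda_1m .
\end{aligned}
\end{equation}
By \eqref{E:T}, $T(x^2)-hT(1)-\alpha T(x)=0$. That is,
\[
\alpha(\Theta_0+kc_8)=h\bigl(\Theta_1+h\Theta_3+m\Theta_4+(h^2+\alpha m)\Theta_5+k(2c_5+c_2\alpha)\bigr).
\]
Here
\begin{gather*}
\Theta_0=c_8^2-2c_4v,\qquad\Theta_1=2(c_5c_8-c_1v-c_4c_9),\\
\Theta_3=2(c_2c_5-c_1c_6-c_3c_4),\qquad\Theta_4=c_2^2-2c_1c_3-2c_4,\qquad\Theta_5=-2c_1 .
\end{gather*}
Substituting these and \eqref{E:lin} gives \eqref{E:II}.
\end{proof}

We also have $T(x^2)-hT(1)=\frac23\dot m=2h\dot\alpha$. Dividing by $h$ and using \eqref{E:Ts} gives
\begin{equation}\label{E:III}
\delta\alpha\equiv-\tfrac12\Theta_1-c_5k\equiv c_1(v-c_4k)+2c_5k\pmod h .
\end{equation}

\subsection{Theta functions.}\label{SS:theta}

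\begin{proof}[\eb{Proof of Proposition \ref{P:div}.}]
For each conjugate $\bL_j$ of $\bL_0$, including $\bL_0$, let $I_j$ be the primitive based at $p$ of a holomorphic form in $\bL_j$. Scale it to have periods $A_j+\tau_j(t)A_j'$, where $A_j,A_j'$ is a flat real basis of $\bL_j$. We may take $\tau_0=t$ and $I_0$ a constant multiple of $z$.

Each totally positive, sufficiently divisible element of $K$ gives a symmetric line bundle on the family of abelian varieties in Theorem \ref{T:M}. Up to factors independent of $t$ and the $I_j$, its factor of automorphy is
\[
\exp\Bigl(-2\pi i\sum_j\beta_j\bigl(A_j'I_j+\tfrac12A_j'^{\,2}\tau_j\bigr)\Bigr).
\]
The vectors $(\beta_j)$ obtained in this way span $\bC^d$.

Pull such a bundle back by the Abel-Jacobi map based at $p$, and twist it by a multiple of $p$ to get degree zero. This is a section of the family of Jacobians. By Theorem \ref{T:M} its image in the quotient with real multiplication is torsion. So after taking a power, the section is given by a character $\exp(2\pi i\chi_t)$, where $\chi_t\in\bW\otimes\bC$ is holomorphic in $t$. Hence on the universal cover of the family there is a holomorphic function, vanishing only over $p$, which transforms by the above factor times such a character.

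Take a linear combination $\Sigma$ of logarithms of these functions that isolates the term $j=0$. Along a loop on which $z$ has period $A+tA'$, it changes by
\[
A'z+\tfrac12A'^2t+\chi_t+\text{constant},\qquad\chi_t\in\bW\otimes\bC .
\]
Near $p$ it is a constant multiple of $\log z$ plus a holomorphic function.

Thus $\Sigma_z$ has periods $A'$ and a pole of order at most 5 at $p$. So $\Sigma_z=\zeta+l_0+l_1x+l_2y$, with the $l_j$ holomorphic in $t$. Differentiating the transformation rule in $t$ shows that $\Sigma_t+\frac12\Sigma_z^2$ has periods $\dot\chi_t\in\bW\otimes\bC$. Also $\Sigma_t$ is regular at $p$.

Suppose $\bL_1$ is conjugate to $\bL_0$. Then $x\omega$ is orthogonal to $\bW$, so
\[
0=\{\Sigma_z^2x\}=\{\zeta_0^2x\}+2l_1h .
\]
Likewise, if $\bL_2$ is conjugate to $\bL_0$, then $\{\zeta_0^2y\}=-2l_2k$. By \eqref{E:pair} and \eqref{E:lin},
\begin{align*}
\{\zeta_0^2x\}&=c_8+2c_2h+2k=c_2h-k,\\
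\{\zeta_0^2y\}&=-(c_9+2c_3h+2m)=c_1k+\eta h .
\end{align*}
This proves the divisibilities over $B$. Lemma \ref{L:cusp} extends them to $\overline B$.
\end{proof}

\subsection{Common zeros of the Higgs fields.}

\begin{proof}[\eb{Proof of Proposition \ref{P:gcd}.}]
Let $Z=\gcd(h,k)$. It avoids the cusps by Lemma \ref{L:cusp}. Congruences are modulo $Z$. We have $m\equiv c_8\equiv c_9\equiv0$. So $v$ and $w$ are units along $Z$, since otherwise the origin would be a singular point of the quartic. By \eqref{E:I}, $c_5$ is divisible by $Z^2$. Hence $c_5=0$.

We now compute $\sD$ modulo $Z$. We have $\zeta_0\equiv\psi/x$, so \eqref{E:psi} gives $\Psi_-\equiv-v(3y+2c_4)/x$ and $\Xi_-\equiv-vc_1y/x$. From $T(1)=0$ we get $\lambda_0\equiv c_1v$. From \eqref{E:dk} with $\phi=y$ we get
\[
\mu_0\equiv\tfrac12[x^1](G_xb-Gb_x)\equiv-c_2v .
\]
Thus
\[
\sD x\equiv v(3y+c_1x+2c_4)/x+\lambda_1x,\qquad\sD y\equiv-v(c_1y/x+c_2)+\mu_1x+\mu_2y .
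\]
The expression $\dot F+F_x\sD x+F_y\sD y$ vanishes on the curve. Modulo $Z$ its terms in $1/x$ cancel, so it is a scalar multiple of $F$. The coefficients of $y^3$ and $x^4$ give $3\mu_2\equiv4\lambda_1$. Those of $xy^2$, $x^2y$ and $y^2$ give
\[
\delta c_1\equiv-3\mu_1,\qquad\delta c_2\equiv-12v-2c_1\mu_1,\qquad\delta c_4\equiv(c_1^2-3c_2)v .
\]
Put $e=c_1^2-3c_2$, a form of weight 2. Together with \eqref{E:III} we have
\begin{equation}\label{E:ode}
\delta e\equiv36v,\qquad\delta c_4\equiv ev,\qquad\delta\alpha\equiv c_1v .
\end{equation}

Suppose $\alpha\neq0$, so that $h=\alpha^2/C$. Dividing \eqref{E:II} by $\alpha$ gives $Cc_4\equiv c_1\alpha$. Both sides have weight 4, so they are equal. Applying $\delta$ gives
\[
(Ce-c_1^2)v\equiv\alpha\,\delta c_1 .
\]
Since $Z$ divides $\alpha^2$, the divisor $\gcd(\alpha,Z)$ has weight at least $5/2$. Hence $Ce=c_1^2$, and so $\alpha\,\delta c_1\equiv0$. As $Z$ has larger weight than $\alpha$, the function $\delta c_1$ vanishes at some point of $Z$. At that point $36Cv=2c_1\delta c_1=0$, a contradiction.

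So $\alpha=0$. Now \eqref{E:ode} gives $c_1\equiv0$, hence $c_1=0$. Equations \eqref{E:I} and \eqref{E:II} become $c_3(3k+2c_2h)=0$ and $c_3c_4=0$. Suppose $c_3\ne0$. Then $c_4=0$, so \eqref{E:ode} gives $c_2=0$, and then $k=0$. This is false, so $c_3=0$.
\end{proof}

\subsection{The case $\eta=0$.} Assume the hypotheses of Proposition \ref{P:eta}. The zeros of $k$ then avoid the cusps. Put $f=x^2-\alpha x-h$. By \eqref{E:lin},
\[
G\equiv f^2+ux^2+w\pmod k .
\]
By \eqref{E:dk} with $\phi=y^2$, we have $\dot k=-\{\zeta_0y\overline\Xi\}+2\mu_2k$. Modulo $k$ we have $\Xi_2\equiv\sigma G_x$, so \eqref{E:pair} gives
\begin{equation}\label{E:kdot}
\begin{aligned}
\dot k\equiv[x^{-1}]\,\sigma G\,\overline{\sigma G_x}&\equiv2v(c_6+4h)+2c_6h^2-4m^2\\
&=2w(u+\alpha^2+2h)+4uh^2\pmod k .
\end{aligned}
\end{equation}

\begin{lem}\label{L:special}
At a point where $k=w=u=0$, the zero of $w$ is simple and $c_1=0$.
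\end{lem}

\begin{proof}
At this point $G=f^2$ and $b=c_2f+ex$, where now $e=c_5+c_2\alpha$. The quartic is smooth at the points $y=f=0$, so $b$ does not vanish at the roots of $f$. Hence $eh\ne0$.

We may replace $\sigma$ by $(x-\alpha)/f$, since this changes $\zeta_0$ by $O(z)$. Then $\sigma G$, $\sigma G_x$ and $\sigma b-eh/f$ are polynomials. By \eqref{E:psi}, with new constants,
\[
\sD x=-eh\psi/f+\lambda_0+\lambda_1x,\qquad\sD y=\mu_0+\mu_1x+\mu_2y .
\]
For $\phi\in\{1,x,x^2\}$, equation \eqref{E:pair} gives
\[
T(\phi)-2\kappa((\lambda_0+\lambda_1x)\phi)=[x^{-1}]\,\phi\bigl((\sigma b-eh/f)^2-e^2h^2/f^2-2a\sigma^2G\bigr)=0 .
\]
By \eqref{E:T} it follows that $\lambda_0=0$ and $\delta h=0$. Since $\alpha^2=Ch$, also $\delta\alpha=0$.

Next apply \eqref{E:dk} to $y\phi$ for $\phi\in\{1,x\}$, and use $T(y)=0$. This gives $2\kappa((\mu_0+\mu_1x)\phi)=[x^{-1}]\,\sigma\phi\,\Xi_0$. Here $\Xi_0=\sigma(G_xb-Gb_x)$ is a polynomial congruent to $2ehf_x$ modulo $f$. So $\mu_0+\mu_1x=ehf_x$.

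As in the previous proof, $\dot F+F_x\sD x+F_y\sD y=0$ on the curve. Applying $\delta$ to the coefficients of $F$, this reads
\[
\delta F=eh\,(\psi F_x/f-f_xF_y)=eh\bigl(f_x(b-y^2)-f(c_1y+b_x)\bigr).
\]
Thus $\delta b=-ehc_1f$ and $\delta G=e^2h(x^2+h)$. In particular
\[
\delta c_5=ehc_1\alpha,\qquad\dot u=e^2h,\qquad\dot w=e^2h^2\neq0 .
\]
By \eqref{E:kdot}, $\dot k=0$ and $\ddot k=2e^2h^2(\alpha^2+4h)$.

Equation \eqref{E:I} reads $c_5w=c_1k(2k+c_2h)$. Its first order terms give $c_5=0$ at our point, so $e=c_2\alpha$ and $c_2\ne0$. Its second order terms give $\dot c_5\dot w=\frac12c_1c_2h\ddot k$, that is,
\[
c_1c_2e^2h^3\alpha^2=c_1c_2e^2h^3(\alpha^2+4h).
\]
Hence $c_1=0$ there.
\end{proof}

\begin{proof}[\eb{Proof of Proposition \ref{P:eta}.}]
Let $Z'=\gcd(k,w)$. The form $h$ is a unit along $Z'$, since otherwise $v=c_8=c_9=0$ at some point and the quartic is singular. By \eqref{E:II}, $Z'$ divides $c_1u$. With Lemma \ref{L:special}, this shows that $Z'$ divides $c_1$.

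Suppose $c_1\ne0$. Then $Z'$ has weight at most 1. By \eqref{E:I}, $k$ divides $c_5w$. So $c_5$ is divisible by a divisor of weight at least 7, and $c_5=0$. Now \eqref{E:I} gives $2k=-c_2h$. Proposition \ref{P:gcd} applies and gives $c_1=0$, a contradiction.

So $c_1=0$, and \eqref{E:I} gives $c_5w=0$. Suppose $w=0$. Then \eqref{E:II} gives $\alpha(3k+2c_2h)+2c_5h=0$. If $\alpha\ne0$, dividing by $\alpha$ shows that $k$ and $h$ both vanish at the zeros of $\alpha$. We saw above that this is impossible when $w=0$. So $\alpha=0$, and then $c_5=0$. Thus $c_5=0$ in every case.

Now \eqref{E:III} gives $\delta\alpha\equiv0\pmod h$. If $\alpha\neq0$, then $\alpha$ divides $\dot\alpha$. This is absurd at a zero of $\alpha$, and $\alpha$ has zeros in $B$ by Lemma \ref{L:cusp}. So $\alpha=0$ and $c_3=\eta-2\alpha=0$.
\end{proof}

\section{Open problems}\label{S:open}

Our results stop short of two natural statements.

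\begin{prob}
List the algebraically primitive Teichm\"uller curves in the non-hyperelliptic components of $\cH(2g-2)$ for $g\ge4$.
\end{prob}

The theta function argument of Section \ref{SS:theta} is available in every genus. What is missing in general is an analogue of Theorem \ref{T:YZ} and of the explicit equation of the curve.

\begin{prob}
Show that a Veech surface with quadratic trace field in a hyperelliptic component covers a surface of genus 2 or a surface in the orbit of some $\Pi_n$.
\end{prob}

Theorem \ref{T:H4} settles this only for $\cH(4)^{hyp}$. Equations \eqref{E:wave}--\eqref{E:F2} already hold for a single plane, but we needed a second plane to show that $H$ is a rational function of $s$.

\end{document}
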